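\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\cO}{\mathcal{O}}
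\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\barfq}{\overline{\mathfrak{q}}}
\newcommand{\rgamma}{\mathbf{R}\Gamma}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[Density of non-vanishing anticyclotomic twists]{On the density of non-vanishing anticyclotomic twists of automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n$ over a CM field which comes from a definite unitary group. We twist it by the anticyclotomic characters of prime order $p$ which ramify only at split primes where the central Euler factor of $\Pi$ is a $p$-adic unit. Under conditions on $p$, we prove that for $100\%$ of these characters the Bloch-Kato Selmer group has dimension zero or one according to the root number, and that in the first case the central value is non-zero. The conditions include Leopoldt's conjecture for the totally real subfield, which is known for abelian fields. The rank $n$ is arbitrary and $p$ need not be ordinary.
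\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The minimalist conjecture predicts that almost every member of a family of self-dual $L$-functions vanishes at the centre to the least order allowed by its root number. By the conjecture of Bloch-Kato \cite{BK}, the same should hold for the dimensions of Selmer groups.

For twists of a fixed form on $\GL_2$, much is known. Anticyclotomic twists of $p$-power conductor were treated by Rohrlich \cite{Ro} and by Cornut and Vatsal (see \cite{CV}). Smith \cite{Sm} determined the distribution of $\ell^\infty$-Selmer groups in many families of twists of prime order $\ell$, and Goldfeld's conjecture on quadratic twists of elliptic curves is the subject of the recent work \cite{OAI}. Mazur-Rubin \cite{MR18} studied characters of fixed order whose ramification is invisible to the mod $p$ Selmer group. On the analytic side, Kriz-Nordentoft \cite{KN} interpolated twists of this kind by horizontal $p$-adic $L$-functions and obtained lower bounds for the number of non-zero values (see also \cite{FN}).

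In higher rank the situation is different. Jiang-Zhang \cite[Conj. 1.1]{JZ} conjectured that the $L$-function of a generic parameter of $U(n)$ has at least one anticyclotomic twist with non-zero central value, and they proved this for $n\leq 4$. A family of twists of fixed order is very small compared with the conductors of its members, and we know of no density one theorem for the central values in such a family when $n$ is large.

The purpose of this article is to prove one for every $n$.

\subsection{Main results}

Let $K$ be a CM field with maximal totally real subfield $F$. Let $\Pi$ be a cuspidal representation of $\GL_n(\bA_K)$ which is a conjugate symplectic twist of a base change from a totally definite unitary group (see \S\ref{sec central}). We write $\varepsilon(\Pi)=\pm1$ for its root number and $V$ for its $p$-adic Galois representation, normalized to have weight $-1$.

Fix a finite set $S$ of places containing the bad ones. We call a prime $\fq\notin S$ of $K$ \emph{silent} if it is split over $F$, $\N\fq\equiv1 \pmod p$, and $L(\half,\Pi_\fq)$ is a $p$-adic unit. Let $\cX$ be the group of anticyclotomic characters of order dividing $p$ which are trivial at $S$ and ramify only at silent primes. We order $\cX$ by the norm of the conductor, and ``almost all'' means ``outside a set of density zero''.

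\begin{theorem}[= Theorem \ref{thm main}]\label{intro main}
Assume that $p$ satisfies Hypothesis \ref{hyp p}. Then the following hold for almost all $\chi\in\cX$.
\begin{itemize}
\item[(i)] If $\varepsilon(\Pi)=+1$, then $L(\half,\Pi\otimes\chi)\neq0$ and $H^1_f(K,V\otimes\chi)=0$.
\item[(ii)] If $\varepsilon(\Pi)=-1$, then $\dim H^1_f(K,V\otimes\chi)=1$.
\end{itemize}
\end{theorem}

For symmetric powers of elliptic curves the hypotheses can be made explicit.

\begin{corollary}[= Corollary \ref{cor main}]\label{intro cor}
Let $E/\QQ$ be an elliptic curve without complex multiplication, $K$ an imaginary quadratic field and $r\geq 1$ an odd integer. Suppose that
\begin{itemize}
\item the root number of $\Sym^rE$ over $K$ is $+1$;
\item $p>r+3$ splits in $K$ and does not divide its class number;
\item $E$ has good ordinary reduction at $p$;
\item $G_\QQ\to{\rm Aut}(E[p])$ is surjective.
\end{itemize}
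Then $L(\Sym^rE/K,\chi,\frac{r+1}{2})\neq0$ for almost all $\chi\in\cX$.
\end{corollary}

\begin{remark}
We do not prove the minimalist conjecture for the family of all anticyclotomic characters of order $p$. The group $\cX$ has about $B(\log B)^{\alpha-1}$ elements of conductor up to $B$, for some $\alpha>0$ (Lemma \ref{lem count}), so it is thinner than that family by a power of $\log B$. In case (ii) we prove nothing about $L'(\half,\Pi\otimes\chi)$.
\end{remark}

\begin{remark}
The bound $\dim H^1_f(K,V\otimes\chi)\leq1$ for almost all $\chi$ needs neither automorphy, nor regularity, nor Leopoldt's conjecture: see Theorem \ref{thm selmer}. The passage to $L$-values uses the endoscopic classification for unitary groups as stated in \cite{Mok}, \cite{KMSW}.
\end{remark}

\subsection{Idea of the proof}

All the twists by $\cX$ have the same mod $p$ Selmer group, say of dimension $s$. Hence the equivariant Selmer complex is given by one $s\times s$ matrix $A$ over a group ring, and $H^1_f(K,V\otimes\chi)$ is the kernel of the specialization $A(\chi)$. Put $\varpi=\zeta_p-1$. Modulo $\varpi^{m+1}$, the function $\chi\mapsto A(\chi)$ behaves like a polynomial of degree $m$.

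Adding one ramified prime changes $A$, to first order, by a height pairing, which we control by the Chebotarev theorem. By iterating this we produce finite configurations of primes, called grids, along which the $m$-th difference of $A(\chi)$ is a prescribed multilinear form of large rank, whatever the remaining ramification of $\chi$ may be. The conductor of almost every $\chi$ contains a grid. The Cauchy-Schwarz inequality then shows that the $m$-th digit of $A(\chi)$ is equidistributed in a suitable direction. This holds for infinitely many $m$, so corank at least two has density zero.

To pass to $L$-values we use a converse theorem in rank zero, proved in Appendix \ref{app}. Applying it to two congruent twists of $\Pi$ with opposite root numbers also determines the parity of $s$.

\subsection{Related topics}

\subsubsection{Governing expansions}
The idea of controlling higher descents through their alternating sums over cubes of twists is due to Smith \cite{Sm}. For silent primes the matrix $A$ replaces his combinatorial arguments, and no effective form of the Chebotarev theorem is needed. The description of height pairings as Bockstein maps is Nekov\'a\v r's \cite[Ch. 11]{Ne}.

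\subsubsection{Converse theorems}
That a central zero forces a non-zero Selmer group was shown under various hypotheses by Skinner-Urban \cite{SU}, Bella\"iche-Chenevier \cite{BC09} and Wan \cite{Wan}. These results exclude the Hodge-Tate weights $0$ and $1$, which occur in Corollary \ref{intro cor}. We therefore include a proof of the version we need. It follows their strategy of deforming a non-tempered form. The use of a holomorphic form which becomes cuspidal when the central value vanishes goes back to Hernandez \cite{He} for $U(2,1)$.

\subsection{General notation}

We fix a complex conjugation $c\in G_F$ and put $g^c:=cgc$. For a place $w$ of $K$, the decomposition and inertia groups are $G_w$ and $I_w$. We fix an isomorphism $\overline\QQ_p\simeq\CC$. Uniformizers correspond to geometric Frobenius elements, so that the cyclotomic character $\cyc$ corresponds to $|\cdot|$. Its Hodge-Tate weight is $+1$. For a lattice $T\subset V$, the group $H^1_f(K_w,T)$ is the inverse image of $H^1_f(K_w,V)$. We fix a primitive $p$-th root of unity $\zeta$ and put $\cO:=\ZZ_p[\zeta]$ and $\varpi:=\zeta-1$.

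\section{Statement of the main results}

We state the result on Selmer groups in \S\ref{sec selmer} and the result on central values in \S\ref{sec central}.

\subsection{Selmer groups}\label{sec selmer}

Let $p$ be odd. Let $T$ be a free $\ZZ_p$-module of finite rank with a continuous action of $G_K$, unramified almost everywhere and de Rham above $p$. Suppose that $T$ has a perfect symmetric pairing with
\begin{equation}\label{pairing}
\langle ga,g^cb\rangle=\cyc(g)\langle a,b\rangle\quad(g\in G_K).
\end{equation}
Put $V:=T\otimes\QQ_p$ and $M:=T/pT$. The field $L_0$ cut out by $M$ and $\mu_p$ is Galois over $F$. Let $S$ be a finite $c$-stable set of finite places of $K$, containing those above $p$ and those at which $T$ or $K/F$ ramifies.

\begin{hypothesis}\label{hyp T}\
\begin{itemize}
\item[(a)] $M$ is absolutely irreducible and $H^1(\Gal(L_0/K),M)=0$.
\item[(b)] $V^{G_w}=0$ for all $w\in S$.
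\item[(c)] Some element of $G_{K(\mu_p)}$ has no non-zero fixed vector in $M$.
\end{itemize}
\end{hypothesis}

A prime $\fq\notin S$ is \emph{silent} if it is split over $F$, $\N\fq\equiv1\pmod p$ and $M^{G_\fq}=0$. Then $\barfq$ is silent too, and $\rgamma(K_\fq,M)=0$ by local duality and the Euler characteristic formula. Condition (c) says exactly that silent primes exist.

Let $\cX$ be the group of characters $\chi:G_K\to\mu_p$ with $\chi(g^c)=\chi(g)^{-1}$ which are trivial on $G_w$ for $w\in S$ and ramify only at silent primes. Let $|\chi|$ be the product of $\N\fq$ over the ramified pairs $\{\fq,\barfq\}$. Densities in $\cX$ are taken with respect to $|\chi|$.

For $w\in S$, let $\cL_w\subset H^1(K_w,M)$ be the image of $H^1_f(K_w,T)$. Let $\cS\subset H^1(K,M)$ be the group of classes which lie in $\cL_w$ for $w\in S$ and are unramified elsewhere. Put $s:=\dim\cS$.

\begin{theorem}\label{thm selmer}
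Assume Hypothesis \ref{hyp T}. For almost all $\chi\in\cX$, the dimension of $H^1_f(K,V\otimes\chi)$ over $\QQ_p(\zeta)$ is $0$ if $s$ is even, and $1$ if $s$ is odd.
\end{theorem}

\subsection{Central values}\label{sec central}

Let $W$ be a totally definite hermitian space of dimension $n$ over $K$. Let $\pi$ be an automorphic representation of $U(W)$ with cuspidal base change ${\rm BC}(\pi)$. Let $\mu$ be a Hecke character of $K$ whose restriction to $\bA_F^\times$ is the $n$-th power of the quadratic character of $K/F$. We put
$$\Pi:={\rm BC}(\pi)\otimes\mu^{-1}.$$
The class of such $\Pi$ is stable under twists by Hecke characters trivial on $\bA_F^\times$. At $\tau:K\hookrightarrow\CC$, the parameter of $\Pi$ is $\bigoplus_i(z/\overline z)^{\lambda_{\tau,i}}$ with $\lambda_{\tau,1}>\dots>\lambda_{\tau,n}$ in $\half+\ZZ$. Let $a_\tau$ be the number of positive $\lambda_{\tau,i}$.

By \cite{Ca1}, \cite{Ca2} and the references there, every $\Pi_w$ is tempered, and there is a semisimple de Rham representation $V$ of $G_K$ whose Frobenius-semisimple Weil-Deligne representation at each finite place $w$ corresponds to $\Pi_w|\cdot|^{1/2}$. Its Hodge-Tate weights at $\tau$ are $\lambda_{\tau,i}+\half$. Temperedness and duality give
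\begin{equation}\label{purity}
V^{G_w}=0,\qquad H^1(K_w,V)=0\ \ (w\nmid p),\qquad H^1_g(K_w,V)=H^1_f(K_w,V)\ \ (w\mid p).
\end{equation}

\begin{hypothesis}\label{hyp p}\
\begin{itemize}
\item[(i)] $p>n+2$ splits completely in $K$ and does not divide its class number.
\item[(ii)] For $w\mid p$, $\Pi_w$ is unramified with distinct Satake parameters.
\item[(iii)] $V$ is defined over $\QQ_p$ and its reduction $M$ is absolutely irreducible.
\item[(iv)] Silent primes exist.
\item[(v)] Leopoldt's conjecture holds for $F$ and $p$.
\end{itemize}
\end{hypothesis}

\begin{remark}
Condition (v) holds if $F/\QQ$ is abelian \cite{Bru}. Suppose that $V$ is irreducible for a density one set of primes, which is expected in general and known for instance when $4\nmid n$ and $7\nmid n$ \cite{FW}. Then (i)--(iii) hold for almost all primes which split completely in a suitable number field, by \cite[Prop. 5.3.2]{BLGGT} and the regularity of the weights. Condition (iv) holds if some element of $G_{K(\mu_p)}$ acts on $M$ by $-1$. This is the case after any quadratic anticyclotomic twist ramified at a new prime.
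\end{remark}

\begin{theorem}\label{thm main}
Assume Hypothesis \ref{hyp p}. For almost all $\chi\in\cX$ we have
$$\dim H^1_f(K,V\otimes\chi)=\frac{1-\varepsilon(\Pi)}{2},$$
and $L(\half,\Pi\otimes\chi)\neq0$ if $\varepsilon(\Pi)=+1$.
\end{theorem}

\begin{corollary}\label{cor main}
Under the assumptions of Corollary \ref{intro cor}, we have $L(\Sym^rE/K,\chi,\frac{r+1}{2})\neq0$ for almost all $\chi\in\cX$.
\end{corollary}

\begin{proof}
By \cite{NT} and quadratic base change, $\Sym^rE/K$ corresponds to a cuspidal $\Pi$ with $n=r+1$. By \cite{KMSW}, it descends to every unitary group for which all its local packets are non-empty.

If $4\mid n$, there is a definite unitary group which is quasi-split at all finite places. Otherwise the archimedean root number is $(-1)^{n/2}=-1$, so the local root number is $-1$ at some finite place $v$ of $\QQ$. (We use an additive character trivial on $\bA_\QQ$.) Then $v$ is non-split and the parameter at $v$ is not of the form $\phi\oplus\phi^{c,\vee}$. Its packet for the non-quasi-split group is therefore non-empty, and we take the definite group which is quasi-split at the finite places other than $v$. So in both cases $\Pi$ is of the required form.

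We check Hypothesis \ref{hyp p}. Conditions (i) and (v) are clear, and ordinarity gives (ii). The image of $G_{K(\mu_p)}$ is ${\rm SL}_2(\FF_p)$. It acts absolutely irreducibly on $\Sym^rE[p]$, and $-1$ acts by $-1$. This gives (iii) and (iv).
\end{proof}

\section{Proof}

Hypothesis \ref{hyp T} is in force in \S\S\ref{sec count}--\ref{sec pf selmer}, where we prove Theorem \ref{thm selmer}. We deduce Theorem \ref{thm main} in \S\ref{sec pf main}. We write characters in $\cX$ as $\zeta^\lambda$ with $\lambda:G_K\to\FF_p$. We say that $\lambda$ is \emph{attached to} $\fq$ if $\zeta^\lambda\in\cX$ ramifies exactly at $\fq$ and $\barfq$.

\subsection{Counting characters}\label{sec count}

\begin{lemma}\label{lem count}\
\begin{itemize}
\item[(i)] There is $\alpha>0$ such that, for every finite set $Q$ of silent primes, the number $N_Q(B)$ of $\chi\in\cX$ unramified at $Q$ with $|\chi|\leq B$ is asymptotic to $c_QB(\log B)^{\alpha-1}$ with $c_Q>0$.
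\item[(ii)] Let $\mathcal P$ be a set of silent primes of positive density, each of which has a character attached to it. For every $\eta>0$ there is a finite $Q\subset\mathcal P$ such that the characters unramified at $Q$ have density less than $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $U\subset K^\times/K^{\times p}$ be the finite group of elements whose valuations outside $S$ are divisible by $p$. By class field theory, a character of $\prod_{w\notin S}\cO_{K_w}^\times$ of order dividing $p$ extends to a Hecke character of order dividing $p$, trivial at $S$, if and only if it kills $U$. The number of extensions is then constant. The same holds for minus parts, since $p$ is odd. By orthogonality, the Dirichlet series of $N_Q$ is a positive multiple of
$$\sum_{u\in U}\prod_v\left(1+c_v(u)\N v^{-z}\right).$$
Here $v$ runs over the primes of $F$ below silent primes and not below $Q$, and $c_v(u)\in\{p-1,-1\}$ is the sum of the values at $u$ of the $p-1$ non-trivial local characters.

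The number $c_v(u)$ depends only on the Frobenius class of $v$ in $L_0(U^{1/p})/F$. Its mean over the primes of $F$ is largest for $u=1$, where it equals some $\alpha>0$. Any $u$ with the same mean gives the same product. The claim now follows from the Selberg-Delange method for Frobenian multiplicative functions (see \cite{Se}).

(ii) We may assume that no two primes of $Q$ are conjugate. Every $\chi\in\cX$ is uniquely the product of a character unramified at $Q$ and powers of the characters attached to $Q$. Hence
$$N_\emptyset(B)=\sum_{I\subset Q}(p-1)^{\#I}N_Q\Bigl(B/\prod_{\fq\in I}\N\fq\Bigr).$$
By (i), the density in question is $\prod_{\fq\in Q}(1+(p-1)/\N\fq)^{-1}$, which can be made arbitrarily small.
\end{proof}

\subsection{The Selmer matrix}

Let $\zeta^{\lambda_1},\dots,\zeta^{\lambda_k}\in\cX$ be independent, and let $\Sigma$ be the union of $S$ and their ramified primes. Let $G_K$ act on the local ring
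$$\Lambda:=\ZZ_p[X_1,\dots,X_k]/((1+X_i)^p-1)_i$$
through $\prod_i(1+X_i)^{\lambda_i}$. For $w\in S$ this action is trivial on $G_w$, and Hypothesis \ref{hyp T}(b) gives a morphism $H^1_f(K_w,T)[-1]\to\rgamma(K_w,T)$. We define
$$C:={\rm Cone}\Bigl(\rgamma(G_{K,\Sigma},T\otimes\Lambda)\oplus\bigoplus_{w\in S}H^1_f(K_w,T)\otimes\Lambda[-1]\to\bigoplus_{w\in S}\rgamma(K_w,T\otimes\Lambda)\Bigr)[-1].$$
No condition is needed at silent primes, where the local cohomology vanishes.

The complex $C$ is perfect and its formation commutes with derived base change. We write $C_R:=C\otimes^{\mathbf L}_\Lambda R$. By (\ref{pairing}), the Kummer dual of $T\otimes\Lambda$ is its conjugate by $c$, and the local conditions at $w$ and $\overline w$ are exact orthogonal complements \cite[Prop. 3.8]{BK}. Global duality \cite[\S6.3]{Ne} therefore gives a perfect pairing $C\otimes^{\mathbf L}_\Lambda C\to\Lambda[-3]$.

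Let $R$ be a quotient of $\Lambda/p$. Since $H^1_f(K_w,T)[p]\simeq M^{G_w}$ and $H^1_f(K_w,T)/p\simeq\cL_w$, the module $\cS_R:=H^1(C_R)$ consists of the classes in $H^1(G_{K,\Sigma},M\otimes R)$ lying in $\cL_w\otimes R$ for all $w\in S$. For $R=\FF_p$ we find $H^0=0$ and $H^1=\cS$, and by duality $H^2=\cS^\ast$ and $H^3=0$. Hence $C$ is represented by a minimal complex
$$\Lambda^s\xrightarrow{A}\Lambda^s$$
in degrees one and two.

We fix a basis of $\cS$, and always use bases which reduce to it and to its dual basis. Thus a bilinear form $J$ on $\cS$ is identified with the matrix such that $J(x,x')={}^tx'Jx$. Let $A(\chi)\in M_s(\cO)$ be the specialization of $A$ at a character $\chi$ in the group generated by the $\zeta^{\lambda_i}$. Then
\begin{equation}\label{corank}
\dim H^1_f(K,V\otimes\chi)={\rm corank}\,A(\chi)\equiv s\pmod 2.
\end{equation}
The equality follows from the definition of $C$. For the congruence, note that $\Ind_K^F(T\otimes\chi)$ has a perfect alternating pairing with values in $\cO(1)$, since (\ref{pairing}) is symmetric and $\cyc(c)=-1$. By \cite{Fl}, its discrete Selmer group modulo the divisible part has a non-degenerate alternating pairing for which $\cO$ is self-adjoint. So this quotient is isomorphic to $N\oplus N$ for some $\cO$-module $N$. The $\varpi$-torsion of the discrete Selmer group is $\cS$, and the congruence follows.

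\subsection{Adding one prime}

Suppose that $\lambda_i$ is attached to $\fq_i$ for $1\leq i\leq k$, where the pairs $\{\fq_i,\barfq_i\}$ are distinct. Put $R:=\FF_p[X_1,\dots,X_k]/(X_1^2,\dots,X_k^2)$ and suppose that $A=0$ over $R$. (This is automatic if $k=0$.) Then $\cS_R$ is free of rank $s$, and $H^2(C_R)$ is its $R$-dual.

Let $L$ be the extension of $L_0$ cut out by the $\lambda_i$. Elements of $\cS_R$ restrict to homomorphisms $G_L\to M\otimes R$. For $g,h\in G_L$ we define an $R$-bilinear form on $\cS_R$ by
$$b_{g,h}(x,x'):=\langle x(g),x'(h)\rangle-\langle x(h),x'(g)\rangle.$$

\begin{proposition}\label{prop one}
Let $g,h\in G_L$. There is a set of silent primes $\fq$ of positive density, each with an attached character $\lambda$, with the following property. If $\lambda$ is adjoined with variable $X$, then $A=X\beta$ over $R[X]/(X^2)$, where $\beta:\cS_R\to H^2(C_R)$ is given by the form $b_{g,h^c}+b_{g^c,h}$.
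\end{proposition}

\begin{proof}
Let $x$ and $x'$ run over cocycles representing a basis of $\cS_R$. Put $y(\sigma):=x'(\sigma^c)$, which is a cocycle with values in the Kummer dual of $M\otimes R$. The class $x\cup y\in H^2(K,R(1))$ is locally trivial everywhere, because the local conditions are orthogonal. Hence it vanishes, and we choose a continuous cochain $z$ with $dz=x\cup y$.

Take a finite Galois extension $N/F$ containing $L$ such that all these cochains factor through $\Gal(N/K)$. Let $S'\supset S$ be a finite $c$-stable set which contains the primes ramified in $N/K$ and generates the class group. Put
$$K':=K(\mu_p,(\cO_{K,S'}^\times)^{1/p}).$$
By Hypothesis \ref{hyp T}(c) there is $\gamma\in\Gal(NK'/K(\mu_p))$ with $M^\gamma=0$. Replacing it by a $p$-power of itself, we may assume that its order is prime to $p$. Let $\fq\notin S'$ be any prime of degree one whose Frobenius class in $\Gal(NK'/K)$ contains $\gamma[g,h]$.

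Such a prime is silent. It splits completely in $K'$, since $K'/K(\mu_p)$ is an abelian $p$-extension. Thus $(\cO_K/\fq)^\times/\cO_{K,S'}^\times$ has order divisible by $p$, and there is a character $\kappa:G_K\to\FF_p$ which is trivial at $S'$ and ramified exactly at $\fq$. Then $\lambda:=\kappa-\kappa^c$ is attached to $\fq$ and trivial at $S'$.

The map $\beta$ is the Bockstein homomorphism. It sends $x$ to the class of $\lambda\cup x$, trivialized at each $w\in S$ by the zero cochain. For $w\in\{\fq,\barfq\}$ write $x|_{G_w}=dm_w$. We choose local cochains $u_w$ with $du_w=\lambda\cup x$ as follows: $u_w=0$ for $w\in S'$, $u_w=-\lambda\cup m_w$ for $w\in\{\fq,\barfq\}$, and $u_w$ unramified otherwise. Since $\lambda\cup x\cup y=-d(\lambda\cup z)$, the cochain formula for global duality gives, up to a universal sign,
$$\beta(x,x')=\sum_w\inv_w(u_w\cup y+\lambda\cup z)=\sum_{w\in\{\fq,\barfq\}}\inv_w\bigl(\lambda\cup(z-m_w\cup y)\bigr).$$
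Indeed, the terms at $S'$ are zero, and the other omitted terms are inflated from $G_w/I_w$.

The cochain $z-m_\fq\cup y$ is an unramified homomorphism on $G_\fq$. Its value at Frobenius is $\Phi(\gamma[g,h])$, where
$$\Phi(\sigma):=z(\sigma)-\langle(\sigma-1)^{-1}x(\sigma),y(\sigma)\rangle.$$
In the same way, $\Phi(\gamma)$ is a value of a homomorphism $\langle\gamma\rangle\to R$, so $\Phi(\gamma)=0$. The commutator $[g,h]$ acts trivially on the coefficients and is killed by $x$ and $y$. Using $dz=x\cup y$ we get
$$\Phi(\gamma[g,h])=\Phi(\gamma)+z([g,h])=\langle x(h),y(g)\rangle-\langle x(g),y(h)\rangle.$$
At $\barfq$ the same holds with $(\gamma^c,g^c,h^c)$ in place of $(\gamma,g,h)$.

For an unramified class $u$ we have $\inv_w(\lambda\cup u)=e_w\,u(\Fr_w)$, where $e_w\in\FF_p^\times$ because $\lambda$ is ramified. As $c$ acts by $-1$ both on $\lambda$ and on $\FF_p(1)$, transport of structure gives $e_\fq=e_{\barfq}$. After rescaling $\lambda$ we obtain
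$$\beta(x,x')=\langle x(g),x'(h^c)\rangle-\langle x(h),x'(g^c)\rangle+\langle x(g^c),x'(h)\rangle-\langle x(h^c),x'(g)\rangle,$$
which is the asserted form.
\end{proof}

\subsection{Construction of grids}

\begin{definition}
Let $J$ be a bilinear form on $\cS$. An \emph{$(m,l)$-grid of type $J$} consists of characters $\lambda_{ij}$ $(1\leq i\leq m,\ 1\leq j\leq l)$, attached to primes $\fq_{ij}$ lying over distinct primes of $F$, with the following property. For every choice of $A$, the coefficient of $X_{1j_1}\cdots X_{mj_m}$ in $A$ modulo $p$ is $J$ if $j_1=\dots=j_m$, and $0$ otherwise.
\end{definition}

By base change, this property persists when further characters are adjoined.

\begin{proposition}\label{prop grid}
Let $x,x'\in\cS$ be linearly independent. There are a form $J$ with $J(x,x')\neq0$ and a class $\nu\in\ZZ/2$ with the following property. Given $m,l\geq1$ with $m\equiv\nu$, and $\eta>0$, there is a finite list of $(m,l)$-grids of type $J$ such that every $\chi\in\cX$ outside a set of upper density at most $\eta$ ramifies at all the primes of one of them.
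\end{proposition}

\begin{proof}
The map $(x,x'):G_{L_0}\to M\oplus M$ is surjective. Otherwise its image would be a proper $G_K$-submodule, so a non-trivial linear combination of $x$ and $x'$ would vanish on $G_{L_0}$, contrary to Hypothesis \ref{hyp T}(a). We can therefore choose $g,h\in G_{L_0}$ with $b_{g,h^c}(x,x')\neq0$. As $p$ is odd, there is $\nu$ such that the form
$$J:=b_{g,h^c}+(-1)^{\nu-1}b_{g^c,h}$$
on $\cS$ satisfies $J(x,x')\neq0$.

We first choose the $\lambda_{ij}$ with $i<m$ one after another, applying Proposition \ref{prop one} each time to the pair $(1,1)$. Then $A=0$ over $R=\FF_p[X_{ij}:i<m]/(X_{ij}^2)$. Let $t_{ij}\in I_{\fq_{ij}}$ satisfy $\lambda_{ij}(t_{ij})=1$. It acts on $M\otimes R$ by $1+X_{ij}$, and $t_{ij}^c$ acts by $1-X_{ij}$. Multiplying $g$ and $h$ by powers of the $t_{ij}$, we may assume that they lie in $G_L$. This does not change $J$, because the classes in $\cS$ are unramified outside $S$.

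For $\xi\in\cS_R$ and $\sigma\in G_L$ we have
$$\xi([t_{ij},\sigma])=X_{ij}\,\xi(\sigma),\qquad \xi([t_{ij},\sigma]^c)=-X_{ij}\,\xi(\sigma^c).$$
Put $g_j:=[t_{1j},[t_{2j},\dots[t_{m-1,j},g]\dots]]$, and choose $\lambda_{mj}$ by applying Proposition \ref{prop one} to $R$ and the pair $(g_j,h)$, avoiding the primes already used. Over $R[X_{mj}]/(X_{mj}^2)$ we obtain
$$A=X_{1j}\cdots X_{mj}\,\bigl(b_{g,h^c}+(-1)^{m-1}b_{g^c,h}\bigr).$$
In any permitted bases, the last factor is congruent to $J$ modulo the maximal ideal of $R$. So we have constructed a grid.

At each of the $ml$ steps, the next prime may be any member of a set of positive density which depends on the earlier choices. By Lemma \ref{lem count}(ii), we can restrict it to a finite subset such that the characters unramified at the whole subset have arbitrarily small density. Doing this inductively gives a finite tree of choices for which these densities add up to at most $\eta$. Its branches form the required list.
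\end{proof}

\subsection{Proof of Theorem \ref{thm selmer}}\label{sec pf selmer}

Fix linearly independent $x,x'\in\cS=\FF_p^s$, and let $J$ and $\nu$ be as in Proposition \ref{prop grid}. Let $\Omega_m$ be the set of $P\in M_s(\cO)$ for which there are lifts $u,u'\in\cO^s$ of $x,x'$ with
$$Pu\equiv0,\qquad {}^tu'P\equiv0\pmod{\varpi^m}.$$
Put $Z_m:=\{\chi\in\cX\mid A(\chi)\in\Omega_m\}$. This set is independent of the choice of $A$, and it decreases with $m$. Write $\overline d$ for upper density. We claim that
\begin{equation}\label{decay}
\overline d(Z_{m+1})\leq p^{-1}\,\overline d(Z_m)\quad\text{if }m\equiv\nu.
\end{equation}

Put $\mathcal G:=M_s(\cO/\varpi^{m+1})$ and $H:=\FF_p\cdot\varpi^mJ\subset\mathcal G$. The set $\Omega_m$ is a union of cosets of $H$, while $\Omega_{m+1}$ meets each coset at most once. Indeed, if $Pu\equiv0$ and ${}^tu'(P+t\varpi^mJ)\equiv0$ modulo $\varpi^{m+1}$, then $tJ(x,x')=0$, so $t=0$.

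Take an $(m,l)$-grid of type $J$ and a character $\chi_0\in\cX$ unramified at its primes. For $a=(a_1,\dots,a_m)$ with $a_i=(a_{ij})_j\in(\FF_p^\times)^l$, put
$$\chi_a:=\chi_0\prod_{i,j}\zeta^{a_{ij}\lambda_{ij}}.$$
We use a single matrix $A$ for the group generated by $\chi_0$ and the grid. Then $A(\chi_a)$ is obtained by substituting $\zeta^{a_{ij}}-1\equiv a_{ij}\varpi\pmod{\varpi^2}$ for $X_{ij}$, and $\varpi$ for the variable of $\chi_0$ if $\chi_0\neq1$.

Given $a^0$, $a^1$ and $\omega\in\{0,1\}^m$, put $a^\omega:=(a_i^{\omega_i})_i$. The alternating sum over $\omega$ kills every monomial which, for some $i$, involves none of the $X_{ij}$. Among the remaining monomials, only the $X_{1j_1}\cdots X_{mj_m}$ have degree at most $m$. Hence
$$\sum_\omega(-1)^{|\omega|}A(\chi_{a^\omega})\equiv\varpi^mJ\sum_{j=1}^l\prod_{i=1}^m(a^0_{ij}-a^1_{ij})\pmod{\varpi^{m+1}}.$$

Let $e$ be a complex character of $\mathcal G$ which is non-trivial on $H$, and write $\mathbb E$ for the average. Applying the Cauchy-Schwarz inequality once in each variable $a_i$, we get
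$$\bigl|\mathbb E_a\,e(A(\chi_a))\bigr|^{2^m}\leq\mathbb E_{a^0,a^1}\,e\Bigl(\sum_\omega(-1)^{|\omega|}A(\chi_{a^\omega})\Bigr)=\theta_e^{\,l},$$
where $\theta_e$ is the average of $e(\varpi^mJ\prod_i(b_i-b_i'))$ over $b,b'\in(\FF_p^\times)^m$. Since $p\geq3$, the product takes both zero and non-zero values, so $|\theta_e|<1$.

Let $\eta>0$. By Fourier inversion on $\mathcal G$, if $l$ is large in terms of $p,s,m,\eta$, then the distribution of $A(\chi_a)$ in $\mathcal G$ differs from its average under $H$ by at most $\eta$ on every subset. Therefore
\begin{equation}\label{box}
{\rm Prob}_a(\chi_a\in Z_{m+1})\leq p^{-1}\,{\rm Prob}_a(\chi_a\in Z_m)+\eta,
\end{equation}
uniformly in the grid and in $\chi_0$.

Now take the list given by Proposition \ref{prop grid} for these $m,l,\eta$. To a conductor divisible by all the primes of a grid in the list, assign the first such grid. The characters with this conductor form a disjoint union of sets $\{\chi_a\}_a$. Summing (\ref{box}) gives $\overline d(Z_{m+1})\leq p^{-1}\overline d(Z_m)+2\eta$. As $\eta$ is arbitrary, (\ref{decay}) follows.

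Consequently $\bigcap_mZ_m$ has density zero. If $A(\chi)$ has corank at least two, its right and left kernels in $\cO^s$ reduce to subspaces of $\FF_p^s$ of dimension at least two. So $\chi\in\bigcap_mZ_m$ for one of the finitely many linearly independent pairs $(x,x')$. Thus the corank is at most one for almost all $\chi$, and (\ref{corank}) completes the proof. \qed

\subsection{Proof of Theorem \ref{thm main}}\label{sec pf main}

Let $T\subset V$ be a stable lattice. It is unique up to scaling, so the polarization of $V$ gives a perfect pairing (\ref{pairing}). This pairing is symmetric by \cite[Thm. 1.2]{BC11}.

By \cite[Thm. A]{Gu}, a representation in characteristic $p$ of dimension at most $p-2$ of a finite group with no non-trivial normal $p$-subgroup is semisimple. The group $\Gal(L_0/K)$ is of this kind, as it acts faithfully on the semisimple module $M\oplus\mu_p$. Since $n+1\leq p-2$, we get $H^1(\Gal(L_0/K),M)=0$. Together with (\ref{purity}), this shows that Hypothesis \ref{hyp T} holds.

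We compute root numbers with an additive character of $\bA_K/(K+\bA_F)$. Then each split place of $F$ contributes $1$, and an archimedean place contributes $(-1)^{a_\tau}$ for a suitable one of its two embeddings $\tau$. A character $\chi\in\cX$ is trivial at all non-split places, so $\varepsilon(\Pi\otimes\chi)=\varepsilon(\Pi)$.

Suppose that $s$ is even. By Theorem \ref{thm selmer}, we have $H^1_f(K,V\otimes\chi)=0$ for almost all $\chi$. For these, $L(\half,\Pi\otimes\chi)\neq0$ by Theorem \ref{thm converse}. In particular $\varepsilon(\Pi)=+1$.

Suppose that $s$ is odd. In view of Theorem \ref{thm selmer}, it remains to show that $\varepsilon(\Pi)=-1$. Fix an embedding $\tau$, inducing a place $w_0\mid p$. Choose $j\in\ZZ$ such that adding $j$ changes the sign of exactly one $\lambda_{\tau,i}$. By Hypothesis \ref{hyp p}(i), the minus part of the Galois group of the maximal abelian pro-$p$ extension of $K$ unramified outside $p$ is $\prod_{v\mid p}(1+p\ZZ_p)$, where $v$ runs over places of $F$. Hence there is an anticyclotomic de Rham character
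$$\psi:G_K\to1+p\ZZ_p,$$
unramified outside $p$, of Hodge-Tate weight $j$ at $w_0$, $-j$ at $\overline w_0$, and $0$ elsewhere. It is trivial at the non-split finite places. Thus $\varepsilon(\Pi\otimes\psi)=-\varepsilon(\Pi)$.

The lattice $T\otimes\psi$ has the same reduction $M$ and satisfies Hypothesis \ref{hyp T}. Let $\cL'_w$ and $s'$ be its local conditions and its Selmer dimension. Both systems of local conditions define self-dual Selmer structures on the symplectic module $\Ind_K^FM$. By \cite[Thm. 1.4]{MR07},
$$s-s'\equiv\sum_{w\in S}\dim\cL_w/(\cL_w\cap\cL'_w)\pmod2.$$
Non-split places contribute nothing. At a split pair $\{w,\overline w\}$, the conditions at $\overline w$ are the annihilators of those at $w$, so the pair contributes $\dim\cL_w-\dim\cL_w'$ modulo $2$. Now
$$\dim\cL_w=\dim H^1_f(K_w,V)+\dim M^{G_w}.$$
The first term is zero for $w\nmid p$, and is the number of positive Hodge-Tate weights for $w\mid p$. Hence $s'$ is even. Theorem \ref{thm converse} allows ramified characters above $p$, so the even case applies to $\Pi\otimes\psi$ and gives $\varepsilon(\Pi\otimes\psi)=+1$. Therefore $\varepsilon(\Pi)=-1$. \qed

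\appendix

\section{The converse theorem in rank zero}\label{app}

Let $\Pi$ and $V$ be as in \S\ref{sec central}. The coefficient field is now a sufficiently large finite extension $E$ of $\QQ_p$.

\begin{theorem}\label{thm converse}
Assume that $p$ is odd and splits completely in $K$, that Leopoldt's conjecture holds for $F$ and $p$, that $V$ is absolutely irreducible, and that $\Pi_w$ is induced from $n$ distinct characters for each $w\mid p$. If $L(\half,\Pi)=0$, then $H^1_f(K,V)\neq0$.
\end{theorem}

These assumptions, including $L(\half,\Pi)=0$, are in force from now on.

\subsection{A holomorphic cusp form}

To a highest weight $(u;v)$ of $U(a)\times U(b)$ we attach the \emph{parameter}
$$\Bigl(u_i+\tfrac{a-b+1}{2}-i\ ;\ v_j+\tfrac{a+b+1}{2}-j\Bigr)_{i,j}.$$
When it is strictly decreasing, it is the Harish-Chandra parameter of the holomorphic discrete series of $U(a,b)$ of that weight. We always subtract the infinity type of $\mu$ from weights and parameters.

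\begin{lemma}\label{lem theta}
There are a unitary group $G$ in $n+2$ variables, a cuspidal representation $\sigma$ of $G$, and a prime $v_0$ of $F$ inert in $K$, with the following properties.
\begin{itemize}
\item[(a)] For finite $v\neq v_0$, the $L$-parameter of $\sigma_v$ is $\mu_v\otimes(\Pi_v\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2})$.
\item[(b)] $\sigma$ is generated by holomorphic forms, whose weight at $\tau$ has parameter
$$(\lambda_{\tau,1},\dots,\lambda_{\tau,a_\tau},-\half\ ;\ \half,\lambda_{\tau,a_\tau+1},\dots,\lambda_{\tau,n}).$$
\end{itemize}
\end{lemma}

\begin{proof}
We take the theta lift of $\pi$ to a skew-hermitian space $W'$ of dimension $n+2$, with both splitting characters equal to $\mu$.

At $\tau$, put $a=a_\tau$ and $b=n-a$. The highest weight of $\pi_\tau$ is $(\alpha,-\beta)+\frac{a-b}{2}$ with $\alpha\in\ZZ_{\geq0}^a$ and $\beta\in\ZZ_{\geq0}^b$. By \cite{KV}, its lift to $U(a+1,b+1)$ is the non-zero lowest weight module of weight $((\alpha,0)+\frac n2;(0,-\beta)-\frac n2)$. This gives (b).

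At a non-split finite place, the first occurrence indices of $\pi_v$ in the two Witt towers add up to $2n+2$ \cite{SZ}. For $v\neq v_0$ we take $W'_v$ in the tower with index at most $n$. Then (a) is \cite[Thm. 4.3]{AG}, and at split places it is \cite{Mi}. We let $v_0$ be an inert prime at which all the data are unramified. There the two indices are $n$ and $n+2$ \cite[Thm. 4.1]{AG}, so both choices of $W'_{v_0}$ give a non-zero lift. We make the choice for which $W'$ exists globally.

By the Rallis inner product formula (\cite{Ya}, \cite{GQT}), a first global occurrence in dimension less than $n$ forces a pole of $L(z,\Pi)$, and one in dimension $n$ forces $L(\half,\Pi)\neq0$. Neither happens, so the lift to $W'$ is cuspidal. By the same results it is non-zero, since $L(\frac32,\Pi)\neq0$ and the local lifts are non-zero.
\end{proof}

\subsection{A family}

Let $w\mid p$ be induced by $\tau$. Put $a_w:=a_\tau$ and $h_{w,i}:=\lambda_{\tau,i}+\half$. Let $\cR$ be the Robba ring, and let $D(-)$ denote the $(\varphi,\Gamma)$-module of a representation of $G_w$.

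The Weil-Deligne representation of $V$ at $w$ is a sum of distinct smooth characters $\phi_{w,1},\dots,\phi_{w,n}$. They have absolute value $|\cdot|^{1/2}$, so they differ from $1$ and $|\cdot|$. Saturated submodules of $D(V)$ correspond to subsets of these characters. We order them so that the first $a_w$ eigenlines span a complement of ${\rm Fil}^0$, and we use the dual ordering at $\overline w$. The corresponding submodule $D_w^+$ has the positive weights $h_{w,1},\dots,h_{w,a_w}$.

Let $\Sigma$ be a finite set of places containing those above $pv_0$ and those at which any of our data ramify.

\begin{proposition}\label{prop family}
There are a smooth connected affinoid curve ${\rm Sp}\,B$, a point $y_0$, an infinite set $Y$ of other points, and a projective $B$-module $\cM$ of rank $n+2$ with a continuous action of $G_{K,\Sigma}$, such that the following hold.
\begin{itemize}
\item[(i)] $\cM_{y_0}^{\rm ss}=V\oplus E\oplus E(1)$, and the generic fibre of $\cM$ is a direct sum of absolutely irreducible representations.
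\item[(ii)] For $y\in Y$, $\cM_y$ is de Rham and pure of weight $-1$.
\item[(iii)] For $w\in\Sigma$ with $w\nmid pv_0$, there is $u_w\in B$ with $u_w(y_0)=1$ such that $u_w(y)$ is a Frobenius eigenvalue on $\cM_y^{I_w}$ for all $y\in Y$.
\item[(iv)] For $w\mid p$, there are continuous characters $\delta_{w,1},\dots,\delta_{w,n+2}:\QQ_p^\times\to B^\times$ which are the parameters of a triangulation of $D(\cM_y)$ for all $y\in Y$. For these $y$, the space $H^0(\bigwedge^iD(\cM_y)\otimes(\delta_{w,1}\cdots\delta_{w,i})_y^{-1})$ is one-dimensional for each $i$.
\item[(v)] At $y_0$ we have $\delta_{w,i}(z)=\phi_{w,i}(z)z^{h_{w,i}}$ for $i\leq a_w$, and $\delta_{w,a_w+1}=1$.
\end{itemize}
\end{proposition}

\begin{proof}
We suppress the twist by $\mu$. We first choose an eigenform in $\sigma$.

Let $w\mid p$. By Lemma \ref{lem theta}(a), $\sigma_w$ is the irreducible unitary induction of $\Pi_w$ and the trivial representation of $\GL_2$. The latter embeds in $|\cdot|^{-1/2}\times|\cdot|^{1/2}$. So the normalized Jacquet module of $\sigma_w|\cdot|^{1/2}$ contains the character
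\begin{equation}\label{refinement}
(\phi_{w,1},\dots,\phi_{w,a_w},1,|\cdot|,\phi_{w,a_w+1},\dots,\phi_{w,n}).
\end{equation}
For $v\nmid pv_0$ below $\Sigma$, $\sigma_v$ is a Langlands quotient for the parabolic subgroup with Levi factor $K_v^\times\times U(n)$. So the character $|\cdot|^{-1/2}$ of $K_v^\times$ occurs in its normalized Jacquet module.

By Casselman's canonical lifting, all these characters are realized on a holomorphic form $f\in\sigma$, as eigenvalues of the operators attached to the contracting elements of the tori in question. Let $\mathcal H$ be the commutative algebra generated by these operators and the spherical operators outside $\Sigma$.

We use the following facts on cuspidal locally analytic overconvergent forms for the Shimura variety of $G$, which is of abelian type (\cite[\S\S1.2--1.4 and \S6]{BP}; see also \cite{Bra}).
\begin{itemize}
\item The cuspidal cohomology attached to the trivial Weyl element is concentrated in degree zero. So, over a small disc in weight space, the forms of slope at most $h$ make up a finite projective module which commutes with specialization.
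\item At a locally algebraic weight which is dominant for the maximal compact subgroup, this module contains the classical holomorphic cusp forms of slope at most $h$.
\item The two spaces are equal if the weight is dominant and sufficiently regular in terms of $h$.
\end{itemize}
We take a disc through the weight of $f$ in a strictly dominant integral direction. It contains infinitely many locally algebraic weights with the same finite part whose parameters are decreasing with gaps tending to infinity. The image of $\mathcal H$ generates a finite torsion-free algebra over the disc. Let ${\rm Sp}\,B$ be the normalization of a component through the eigensystem of $f$, let $y_0$ lie above that eigensystem, and let $Y$ be the set of points above those weights. We freely remove finitely many points from $Y$.

Each $y\in Y$ comes from a cuspidal representation $\sigma_y$ of very regular weight, whose Arthur parameter is therefore generic. By \cite{Mok}, \cite{KMSW}, \cite{Ca1} and \cite{Ca2}, it is tempered everywhere and has a Galois representation which matches $\sigma_y|\cdot|^{1/2}$ at all finite places. The traces interpolate to a pseudocharacter with values in $B$. After a finite cover of the curve, this is the trace of a module $\cM$ as in (i) (see \cite[\S\S7.5, 7.8]{BC09}). All but finitely many fibres are semisimple, which gives (ii).

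Suppose that a character of $K_w^\times$ occurs in the normalized Jacquet module of a tempered representation for the parabolic subgroup above. Then it is $\rho|\cdot|^{(k-1)/2}$ for a summand $\rho\boxtimes S_k$ of the parameter. (For discrete series see \cite[Lem. 3.6]{MT} and \cite{Mg}; the tempered and split cases follow from the geometric lemma.) So it occurs in the kernel of the monodromy operator. For $\sigma_y$, the character cut out by $\mathcal H$ is unramified, since it is so at $y_0$ and the curve is connected. After the twist by $|\cdot|^{1/2}$ it specializes to $1$ at $y_0$. This proves (iii).

The operators at $p$ give characters $\delta_{w,i}$. At every classical point, including $y_0$, they have the form $\phi_i(z)z^{k_i}$, where $(\phi_i)_i$ is the refinement and $(k_i-\half)_i$ is the parameter of the weight. So (v) follows from (\ref{refinement}) and Lemma \ref{lem theta}(b). The valuations of the $\delta_{w,i}(p)$ are bounded on the curve, while the gaps $k_i-k_{i+1}$ tend to infinity along $Y$. Hence the refinement at $y$ is numerically non-critical (see \cite[\S2.4]{BC09}), and $\phi_1\cdots\phi_i$ is the only character of least slope in the $i$-th exterior power. This proves (iv).
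\end{proof}

\subsection{An extension}

We may replace $\cM$ by any stable lattice in its generic fibre, since this changes only finitely many fibres. Thus we may write $\cM=\cM'\oplus\cM''$, where $\cM'$ is generically absolutely irreducible and $\cM'_{y_0}$ has the trivial constituent.

The rank of $\cM'$ is at least two. Otherwise it is a character $\kappa$ with $\kappa_{y_0}=1$. By Proposition \ref{prop family}(ii), $\kappa_y\kappa_y^c\cyc^{-1}$ has finite order for $y\in Y$. So the logarithm of $\kappa\kappa^c\cyc^{-1}$ vanishes identically on an open subgroup of $G_K$, which is false at $y_0$.

Choose $e\in E[G_K]$ acting by $1$ on $E$ and by $0$ on $V\oplus E(1)$. By Hensel's lemma, $e$ has an eigenvector in the completion of $\cM'$ at $y_0$ whose eigenvalue specializes to $1$. We modify $\cM'$ at $y_0$ so that its completion is generated by the $G_K$-orbit of this vector. Then $E$ is the only irreducible quotient of $\cM'_{y_0}$. Hence $\cM_{y_0}$ has a quotient $P$ which is a non-split extension
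$$0\to U\to P\to E\to0,\qquad U\in\{V,E(1)\}.$$
Let $\xi\in H^1(G_{K,\Sigma},U)$ be its class.

\begin{lemma}\label{lem local}\
\begin{itemize}
\item[(i)] The class $\xi$ is trivial at every $w\in\Sigma$ with $w\nmid pv_0$.
\item[(ii)] Let $w\mid p$. If $U=E(1)$, then $\xi$ is trivial at $w$. If $U=V$, then its restriction to $G_w$ comes from $H^1(D_w^+)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Proposition \ref{prop family}(iii) and semicontinuity, the submodule of $\cM^{I_w}$ on which Frobenius acts by $u_w$ is non-zero. It is saturated in $\cM$, so $\cM_{y_0}^{G_w}\neq0$. As $V$ and $E(1)$ have no $G_w$-invariants, these invariants map onto $E$ and split $P$.

(ii) We omit the index $w$, and put $\Delta_i:=\delta_1\cdots\delta_i$ and $D:=D(\cM_{y_0})$. By \cite[Thms. 4.4.3 and 4.4.5]{KPX}, the cohomology of $\bigwedge^iD(\cM)\otimes\Delta_i^{-1}$ is computed by a complex of finite projective $B$-modules in degrees $[0,2]$, compatibly with base change. Since $B$ is a Dedekind domain, Proposition \ref{prop family}(iv) gives an invariant element $\omega_i$ whose fibre at $y_0$ is non-zero.

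At each $y\in Y$, the fibre of $\omega_i$ lies in the determinant of the $i$-th step of the triangulation. So the $\omega_i$ satisfy the Pl\"ucker relations of the flag variety at all points of $Y$, and hence identically. At $y_0$ they define a flag of saturated $(\varphi,\Gamma)$-submodules $D_i\subset D$ with injections $\cR(\Delta_{i,y_0})\hookrightarrow\det D_i$.

Put $D':=D_{a+1}$, and let $t\in\cR$ be Fontaine's element. By Proposition \ref{prop family}(v), the constituents of $D'[1/t]$ are those attached to $\phi_1,\dots,\phi_a$ and $1$. Choose a composition series of $\cM_{y_0}$ whose top two factors form $P$. The graded pieces which it induces on $D'$ are a submodule $D'_V\subset D^+$ of rank $a$, a non-zero submodule $D'_E\subset\cR$, and zero in $D(E(1))$. We obtain injections
$$\cR(\Delta_{a+1,y_0})\hookrightarrow\det D'\simeq\det D_V'\otimes D'_E\hookrightarrow\det D^+\otimes\cR\simeq\cR(\Delta_{a+1,y_0}).$$
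A non-zero endomorphism of a $(\varphi,\Gamma)$-module of rank one is an isomorphism. Hence $D'_V=D^+$ and $D'_E=\cR$. So the image of $D'$ in $D(P)$ maps onto $\cR$, with kernel $0$ if $U=E(1)$ and kernel $D^+$ if $U=V$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm converse}}

Suppose that $U=E(1)$. By Kummer theory and Lemma \ref{lem local}, $\xi$ is a non-zero element of
$$\cO_K[1/v_0]^\times\otimes E=\cO_F[1/v_0]^\times\otimes E$$
whose $p$-adic logarithms all vanish. Taking the norm to $\QQ$ shows that its valuation at $v_0$ is zero. This contradicts Leopoldt's conjecture.

Hence $U=V$. The weights of $D^+_w$ are positive, so every extension of $\cR$ by $D_w^+$ is de Rham. By Lemma \ref{lem local}(ii), $\xi$ lies in $H^1_g(K_w,V)$ for all $w\mid p$. By (\ref{purity}), it is a non-zero element of $H^1_f(K,V)$. \qed

\end{document}
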